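\documentclass[11pt]{article}
\usepackage[a4paper,margin=29mm]{geometry}
\usepackage{amsmath,amssymb,amsthm,enumitem}
\usepackage[colorlinks=true]{hyperref}
\newcommand{\Q}{\mathbb Q}
\newcommand{\Z}{\mathbb Z}
\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\cS}{\mathcal S}
\newcommand{\cB}{\mathcal B}
\newcommand{\cP}{\mathcal P}
\newcommand{\cR}{\mathcal R}
\newcommand{\bG}{\mathbf G}
\newcommand{\be}{\mathbf e}
\newcommand{\GL}{\operatorname{GL}}
\newcommand{\SL}{\operatorname{SL}}
\newcommand{\Sym}{\operatorname{Sym}}
\newcommand{\Wr}{\operatorname{Wr}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\DHm}{\mathrm{DH}}
\newcommand{\ip}[2]{\langle #1,#2\rangle}
\newtheorem{theorem}{Theorem}[section]
\newtheorem*{introconjecture}{Conjecture}
\newtheorem*{introtheorem}{Theorem}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
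\newtheorem{definition}[theorem]{Definition}
\newtheorem{notation}[theorem]{Notation}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\title{Gouv\^ea's Slope Distribution in Higher Rank}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Let $p$ be any prime and $n\ge2$. We consider automorphic forms of fixed level on a definite unitary group in $n$ variables, unramified at a place where the group is $\GL_n(\Q_p)$. In weights close to $\Sym^k$, we prove that their Newton slopes, divided by $k$, become uniformly distributed on the simplex $x_1\ge px_2\ge\dots\ge p^{n-1}x_n\ge0$, $\sum x_i=1$. For $n=2$ this is the distribution predicted by Gouv\^ea. For weights growing in an arbitrary regular direction, we determine the limit distribution near the ordinary point. There is no hypothesis on residual representations.
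\end{abstract}

\tableofcontents

\section{Introduction}

The slope of an eigenform of level prime to $p$ is the $p$-adic valuation of its eigenvalue $a_p$. Individual slopes behave irregularly, but Gouv\^ea found numerically that they obey a simple law in large weight.

\begin{introconjecture}[Gouv\^ea {\cite{Gou}}; see {\cite[Conjecture~2.1.1]{BG}}]
Let $p\nmid N$. As $k\to\infty$, the numbers $v_p(a_p(f))/(k-1)$, for the eigenforms $f\in S_k(\Gamma_0(N))$, become uniformly distributed on $[0,\frac1{p+1}]$.
\end{introconjecture}

Bergdall and Pollack showed that the slopes of their ghost series follow this law \cite{BP}. The proof of the ghost conjecture in the generic case therefore has the following consequence.

\begin{introtheorem}[Liu--Truong--Xiao--Zhao {\cite{LTXZ}}]
Let $p\ge11$. Gouv\^ea's distribution holds for the eigenforms with a fixed absolutely irreducible residual representation that is reducible and very generic at $p$.
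\end{introtheorem}

For $\GL_n(\Q_p)$ an eigenform has $n$ slopes, and one asks for their joint distribution. On definite unitary groups, Chenevier \cite{Che} bounded the Newton polygon of $U_p$ from below, and Loeffler \cite{Loe} computed slopes for $n=3$, in particular in the weights $(k,0,0)$. Near the boundary of weight space, Ye \cite{Ye} gave upper and lower bounds of the same order of growth, with different constants. We know of no earlier limit law at level prime to $p$ for any $n\ge3$.

This paper establishes such a law for every $n$ and $p$. We fix a definite unitary group, a level, and a place $v$ at which the group is $\GL_n(\Q_p)$ and the level is $\GL_n(\Z_p)$. The standing hypotheses are (1)--(3) of Section~\ref{sec:setup}. Let $\lambda=\lambda^{(k)}\in\Z^n$ be the weight at $v$. The \emph{slope vector} $s(\pi)=(s_1\ge\dots\ge s_n)$ of an automorphic representation $\pi$ consists of the valuations of its Satake parameters at $v$. It satisfies $\sum s_i=\sum\lambda_i$. Let $\mathfrak m_k$ be the probability measure on $\R^n$ that gives equal mass to the points $s(\pi)/k$ attached to a basis of eigenforms. Put $[j]=(p^j-1)/(p-1)$ and $[n]!=[1][2]\cdots[n]$.

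\begin{theorem}[Gouv\^ea's distribution for $\GL_n$]\label{thm:main}
Suppose that $\lambda=(k,0,\dots,0)$, or more generally that
\begin{equation}\label{eq:sym}
 \lambda=(k,0,\dots,0)+O\bigl(k/(\log k)^5\bigr).
\end{equation}
As $k\to\infty$, the measures $\mathfrak m_k$ converge weakly to the uniform probability measure on the simplex
\[
 \cR=\{x\in\R^n:\ x_1\ge px_2\ge p^2x_3\ge\dots\ge p^{n-1}x_n\ge0,\quad x_1+\dots+x_n=1\}.
\]
\end{theorem}

For example, let $a_p(\pi)$ be the sum of the Satake parameters. The theorem shows that almost all eigenforms have distinct slopes, so that $v_p(a_p)=s_n$. Since $[n]x_n$ is a barycentric coordinate on $\cR$, the proportion of eigenforms with $v_p(a_p)\ge tk$ tends to
\[
 \Bigl(1-\frac{p^n-1}{p-1}\,t\Bigr)^{n-1}\qquad\Bigl(0\le t\le\frac{p-1}{p^n-1}\Bigr).
\]
For $n=2$ this is the uniform law on $[0,\frac1{p+1}]$.

Our second result concerns regular directions. For $\lambda_\infty\in\R^n$, let $\DHm$ be the Duistermaat--Heckman measure, that is, the law of the diagonal of a uniformly random Hermitian matrix with spectrum $\lambda_\infty$.

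\begin{theorem}[Distribution near the ordinary point]\label{thm:regular}
Suppose that $\lambda/k$ tends to a vector $\lambda_\infty$ with strictly decreasing coordinates. There is a neighbourhood $\mathcal U$ of $\lambda_\infty$, depending only on $p$ and $\lambda_\infty$, such that
\[
 \lim_{k\to\infty}\int\varphi\,d\mathfrak m_k=[n]!\int\varphi\,d\DHm
\]
for every continuous function $\varphi$ with compact support in $\mathcal U$.
\end{theorem}

Theorem~\ref{thm:regular} describes a positive proportion of the eigenforms. We do not determine the whole limit measure in regular directions; Remark~\ref{rem:LR} states the expected answer.

The proofs take place in one weight at a time and use no $p$-adic families. Each point of the standard apartment of $\GL_n(\Q_p)$ defines a norm on automorphic forms. A Wronskian estimate shows that the logarithm of this norm is almost convex across a wall, as long as its gradient satisfies an inequality involving $p+1$. These inequalities cut out $\cR$. Such information controls about $(\log k)^3$ iterates of a Hecke operator at $v$. It does not by itself locate the eigenvalues, because the eigenvectors could be almost parallel. We exclude this possibility by an archimedean bound for the congruences between eigenforms.

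\section{Notation and automorphic input}\label{sec:setup}

We fix here the global data and the norms, and state the results on base change that we use.

\begin{enumerate}[label=(\arabic*)]
\item Let $F$ be a CM field with maximal totally real subfield $F^+$, such that $F/F^+$ is unramified at all finite places. Let $\bG/F^+$ be the unitary group of a totally definite Hermitian form on $F^n$, quasi-split at all finite places. Let $v$ be a place of $F^+$ that splits in $F$ and has $F_v^+=\Q_p$. Identify $\bG(F^+_v)$ with $G=\GL_n(\Q_p)$, and put $K=\GL_n(\Z_p)$.

\item The level away from $v$ is a fixed compact open subgroup $K^v=\prod_{u\ne v}K_u$, hyperspecial at the inert places. We assume that every conjugate of $KK^v$ meets $\bG(F^+)$ trivially.

\item Fix $\overline\Q_p\cong\C$, with $|p|=p^{-1}$ on $\overline\Q_p$. For $k$ in an infinite set of positive integers, let $W=V\otimes_{\Q_p}V'$ be an irreducible algebraic representation of $\operatorname{Res}_{F^+/\Q}\bG$ over $\overline\Q_p$. Here $V$ is the $\Q_p$-representation of $G$ of highest weight $\lambda$, and $V'$ accounts for the other embeddings of $F^+$. We assume that the highest weights of $V$ and $V'$ have entries $O(k)$ and that $\lambda_1-\lambda_n\to\infty$.

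\item From now on $\log=\log_p$, and
\[
 \ell=\log k,\qquad E=k/\ell^5,\qquad \Delta=k/\ell^4 .
\]
Implied constants may depend on the fixed data and on points and vectors of $\R^n$ chosen independently of $k$. They never depend on $k$ or on a form. We always take $k$ sufficiently large.

\item Give $V'$ the norm attached to a $K^v$-stable lattice. Let $\cB$ be the space of continuous functions $b:\bG(F^+)\backslash\bG(\mathbb A_{F^+}^\infty)\to V'$ with $b(hu)=u^{-1}b(h)$ for $u\in K^v$. Right translation by $G$ preserves the supremum norm on $\cB$. Let $\cS$ be the space of smooth vectors for the diagonal action of $G$ on $\cB\otimes V$. As in \cite{Gro},
\[
 \cS=\bigoplus_\pi\cS[\pi],\qquad \cS[\pi]\cong\bigl((\pi^{v,\infty})^{K^v}\otimes\pi_v\bigr)^{\oplus m(\pi)},
\]
where $\pi$ runs over the automorphic representations with $\pi_\infty\cong W^\vee$. If $\pi_v$ is the spherical constituent of the normalized induction of $\psi_1\otimes\dots\otimes\psi_n$, its Satake parameters are the $\psi_j(p)$. The measure $\mathfrak m_k$ counts $\pi$ with multiplicity $\dim\cS[\pi]^K$.

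\item Let $\be_1,\dots,\be_n$ be the standard basis of $\R^n$. Put $\omega_i=\be_1+\dots+\be_i$, and $\theta_\nu=\operatorname{diag}(p^{-\nu_1},\dots,p^{-\nu_n})$ for $\nu\in\Z^n$. Embed $V$ in $(\Q_p^n)^{\otimes N}\otimes\det^{\lambda_n}$, with $N=O(k)$, and give it the induced norm. Write $f\in\cS$ as the sum of its components $f_\mu\in\cB\otimes V_\mu$ in the weight spaces, and define
\[
 \|f\|_x=\max_\mu\|f_\mu\|\,p^{\ip\mu x}\qquad(x\in\R^n).
\]
Then $\log\|f\|_x$ is convex in $x$. We have $\|\theta_\nu f\|_x=\|f\|_{x+\nu}$, and $\|wf\|_{wx}=\|f\|_x$ for $w\in S_n$. Taking $\nu=\omega_n$ gives $\sum s_i=\sum\lambda_i$. The parahoric subgroup
\[
 P_x=\{g\in G:\ v_p(g_{ab})\ge x_a-x_b\text{ for all }a,b,\quad v_p(\det g)=0\}
\]
preserves $\|\cdot\|_x$, as one checks on diagonal and elementary matrices.

\item The \emph{walls} are the hyperplanes $x_a-x_b=r$ with $r\in\Z$, and the \emph{alcoves} are the components of their complement. For an alcove $C$, put $I_C=P_x$ for any $x\in C$. Let $e_C$ and $e_K$ be the operators of averaging over $I_C$ and $K$. Let $C_0=\{x_1>\dots>x_n>x_1-1\}$, so that $I=I_{C_0}$ is the lower Iwahori subgroup. By (2), there is a constant $h_K$ such that
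\[
 \dim\cS^K=h_K\dim W,\qquad \dim\cS^I=[n]!\,h_K\dim W .
\]

\item A point of $\R^n$ is \emph{generic} if it lies on no rational affine hyperplane. A \emph{generic point of a wall} lies on no rational affine hyperplane other than that wall. A line of rational direction that passes through a generic point, or transversally through a generic point of a wall, meets walls only in their generic points.

Fix a generic $x_0\in C_0$ with $|x_0|_\infty\le(2p+1)^{-n^2-3}$, and write $\|f\|=\|f\|_{x_0}$. For $f\ne0$ the maximum defining $\|f\|$ is attained at a unique weight $\mu(f)$, the \emph{leading weight} of $f$.

\item If $f\in\cS^{I_C}$ and $x\in\overline C$, then $\|f\|_x$ can be computed from the values of $f$ at a fixed set of representatives for the double cosets of level $I_CK^v$. Consequently, if all nonzero elements of a subspace $Z\subset\cS^I$ have leading weights in a set $\mathcal M$, then
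\begin{equation}\label{eq:count}
 \frac{\dim Z}{\dim\cS^I}\le\frac1{\dim V}\sum_{\mu\in\mathcal M}\dim V_\mu .
\end{equation}
Indeed, an element of $Z$ is determined by the components in $\mathcal M$ of these values.
\end{enumerate}

\begin{proposition}\label{prop:bc}
Each $\pi$ occurring in $\cS$ has a base change $\Pi$ to $\GL_n(\mathbb A_F)$. It is a conjugate self-dual, regular algebraic, isobaric representation, compatible with local base change at the finite places and with infinitesimal characters. It determines $\pi$. If $\Pi$ is cuspidal, then $m(\pi)=1$, the finite components of $\Pi$ are tempered, and the $\operatorname{Aut}(\C)$-conjugates of $\Pi$ are cuspidal.
\end{proposition}

\begin{proof}
Existence and multiplicity one are \cite[Corollaire~5.3, Th\'eor\`emes~5.4 and~5.9]{Lab}, together with the description of the discrete spectrum in \cite{MW}; see also \cite[Theorem~2.2]{Gue}. Local base change is injective at split places, and on spherical representations at inert places. The last two assertions are \cite[Theorem~1.2]{Car} and \cite[Th\'eor\`eme~3.13]{Clo}.
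\end{proof}

\section{Congruences between eigenforms}\label{sec:cong}

In this section $S$ denotes $\cS^K$ or $\cS^I$, and $S[\pi]=S\cap\cS[\pi]$. We bound the projections onto the spaces $S[\pi]$ after discarding a small proportion of them.

Let $\Sigma$ be the set of $\pi$ with $S[\pi]\ne0$ and cuspidal base change. By Proposition~\ref{prop:bc} and Bernstein's uniform admissibility theorem \cite{Ber}, $\dim S[\pi]=O(1)$ for $\pi\in\Sigma$. Since the level is fixed, each local component of a representation $\pi$ occurring in $S$ lies in one of finitely many Bernstein components. Hence all conductors below are bounded.

\begin{lemma}\label{lem:cusp}
The sum of the spaces $S[\pi]$ with $\pi\notin\Sigma$ has dimension $o(\dim S)$.
\end{lemma}

\begin{proof}
Fix a split place $u\nmid p$ with $K_u$ hyperspecial, and let $z_1,\dots,z_n$ be the Satake parameters at $u$. Let $\mathcal H$ be the algebra of spherical Hecke operators at $u$ supported on elements of unit determinant. It is the algebra of symmetric Laurent polynomials of degree zero in the $z_j$.

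For $t\in\mathcal H$, the trace formula writes $\tr(t\mid S)$ as a finite sum $\sum_\gamma c_\gamma\tr(\gamma\mid W)$, where $\gamma\in\bG(F^+)$ and $c_\gamma$ do not depend on $k$. The identity contributes $t(1)\dim S$. A central $\gamma$ in the sum lies in $KK^v$, so it is trivial. For noncentral $\gamma$ we have $\tr(\gamma\mid W)=o(\dim W)$, because the normalized irreducible characters of $\mathrm{SU}(n)$ tend to zero at every noncentral element \cite{Rag}. Thus $\tr(t\mid S)/\dim S\to t(1)$. The Satake parameters of unitary representations lie in a compact set. By Stone--Weierstrass, those of $S$, taken up to scaling, become equidistributed for the Plancherel measure. This measure is absolutely continuous on the compact torus.

Suppose that $\Pi$ has a cuspidal isobaric summand $\Pi_1$ of smaller rank. The central characters of $\Pi_1$ and $\Pi$ have bounded conductor. For given $k$, the infinitesimal character leaves $O(1)$ choices for their archimedean components, so there are $O(1)$ such characters. Hence there is a uniformly bounded set $\mathcal X_k\subset\C$ of cardinality $O(1)$ such that the parameters of every $\pi\notin\Sigma$ are zeros of
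\[
 Q_k=\prod_{\emptyset\ne A\subsetneq\{1,\dots,n\}}\ \prod_{c\in\mathcal X_k}\Bigl((z_1\cdots z_n)^{-|A|}\prod_{j\in A}z_j^n-c\Bigr)\in\mathcal H .
\]
Every subsequence of $(Q_k)$ has a further subsequence with a nonzero limit $Q$. The Plancherel measure of the closed set $\{|Q|\le\epsilon\}$ tends to zero with $\epsilon$, and the lemma follows.
\end{proof}

Let $\mathcal Q$ be the set of places $w\nmid p$ of $F$ that lie over a split place with hyperspecial level. For $w\in\mathcal Q$ and $1\le j\le n$, let $T_{w,j}$ be the usual double coset operator. Its eigenvalue is $(Nw)^{j(n-j)/2}$ times the $j$-th elementary symmetric function of the Satake parameters of $\Pi_w$. For a monomial $t=\prod T_{w,j}^{n_{w,j}}$, put $N(t)=\prod(Nw)^{jn_{w,j}}$. Such a monomial is a sum of translations at places prime to $p$, so $\|tf\|\le\|f\|$.

The next lemma is the almost orthogonality argument of Duke and Kowalski \cite{DK}.

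\begin{lemma}\label{lem:indep}
There is a constant $B$ such that the eigenvalue systems of the $\pi\in\Sigma$ are linearly independent on the monomials $t$ with $N(t)\le k^B$.
\end{lemma}

\begin{proof}
For $\pi,\pi'\in\Sigma$, Cauchy's identity gives
\[
 \prod_{w\in\mathcal Q}L(s,\Pi_w\times\widetilde\Pi'_w)=\sum_\kappa a_\pi(\kappa)\overline{a_{\pi'}(\kappa)}\,N(\kappa)^{-s}.
\]
Here $\kappa=(\kappa_w)$ runs over finitely supported families of partitions with at most $n$ parts, $N(\kappa)=\prod(Nw)^{|\kappa_w|}$, and $a_\pi(\kappa)$ is the corresponding product of Schur polynomials. Thus $a_\pi(\kappa)$ is the eigenvalue of a linear combination, independent of $\pi$, of monomials with $N(t)=N(\kappa)$.

Almost all places outside $\mathcal Q$ have degree at least two over $\Q$. By temperedness, the product of the omitted Euler factors and its inverse are holomorphic and uniformly bounded on $\operatorname{Re}s\ge3/4$. In this half-plane, $L(s,\Pi\times\widetilde\Pi')$ is holomorphic, except for a simple pole at $s=1$ when $\Pi\cong\Pi'$ \cite{MW}. (Other twists by $|\det|^{it}$ are excluded by conjugate self-duality.) The analytic conductors are $k^{O(1)}$. So, for some constant $A$, the convexity bound gives $L\ll(k+|s|)^A$ away from the pole, and the residue is $\gg k^{-A}$ by \cite[Theorem~3]{Bru}. Mellin inversion now yields
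\[
 \sum_\kappa a_\pi(\kappa)\overline{a_{\pi'}(\kappa)}\,e^{-N(\kappa)/X}=\delta_{\pi,\pi'}\,r_\pi X+O(k^AX^{3/4}),\qquad r_\pi\gg k^{-A}.
\]
The terms with $N(\kappa)>X^2$ contribute $O(1)$. As $|\Sigma|\le\dim S=k^{O(1)}$, the truncated Gram matrix is diagonally dominant when $X$ is a large enough fixed power of $k$.
\end{proof}

We turn this into a $p$-adic statement by the product formula. For archimedean estimates of discriminants of Hecke algebras in weight two, compare \cite[Section~5]{CE}.

\begin{proposition}\label{prop:projectors}
There is a subset $\Sigma'\subset\Sigma$ such that $S'=\bigoplus_{\pi\in\Sigma'}S[\pi]$ has codimension $o(\dim S)$ in $S$, and the components $f_\pi$ of every $f\in S'$ satisfy
\[
 \|f_\pi\|\le p^{O(k\ell^2)}\|f\| .
\]
\end{proposition}

\begin{proof}
Put $D=|\Sigma|$. By Lemma~\ref{lem:indep}, choose monomials $t_1,\dots,t_D$ with $N(t_j)\le k^B$ whose matrix of eigenvalues is invertible.

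Let $q$ be any prime. In any $q$-adic model of $S$, the operator $T_{w,j}$ has norm at most $1$ if $w\nmid q$, and at most $q^{O(k)}$ if $w\mid q$. So there is a fixed integer $c$ such that the eigenvalues of $t_j'=N(t_j)^{ck}t_j$ are algebraic integers. Every conjugate of an eigenvalue of $t_j$ is an eigenvalue of $t_j$ in a conjugate weight. By unitarity, its complex absolute value is at most $\deg t_j\le N(t_j)^{O(1)}$.

Let $\mathbf A$ be the matrix of eigenvalues of the $t_j'$, with rows indexed by $\Sigma$. The space $S$ and its Hecke operators are defined over the Galois closure $\widetilde F$ of $F$. Unramified base change commutes with $\operatorname{Aut}(\C)$. By Proposition~\ref{prop:bc} and strong multiplicity one for isobaric representations, $\operatorname{Aut}(\C/\widetilde F)$ therefore permutes the rows of $\mathbf A$. Hence $(\det\mathbf A)^2$ is a nonzero integer of $\widetilde F$, all of whose conjugates are bounded by $p^{O(Dk\ell)}$. Taking its norm gives
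\[
 v_p(\det\mathbf A)=O(Dk\ell).
\]

Let $0\le l_1\le\dots\le l_D$ be the valuations of the elementary divisors of $\mathbf A$ over $\overline\Z_p$, and put $r=D-\lfloor D/\ell\rfloor$. Then $l_r\le v_p(\det\mathbf A)/(D-r+1)=O(k\ell^2)$. Choose an $r\times r$ submatrix whose determinant has the least valuation, namely $l_1+\dots+l_r$, and let $\Sigma'$ be its set of rows. By Cramer's rule, the entries of its inverse have valuation at least $-l_r$. Thus each projection $S'\to S[\pi]$ is a linear combination of the $t_j'$ with coefficients of absolute value at most $p^{l_r}$. The assertion on the codimension follows from Lemma~\ref{lem:cusp} and $\dim S[\pi]=O(1)$.
\end{proof}

\section{Binary forms and Wronskians}\label{sec:binary}

This section proves the rank one estimate that governs the crossing of a wall. It is a $p$-adic zero estimate, obtained by the Wronskian method of Diophantine approximation.

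Let $\cP_m=\Sym^m(\Q_pX\oplus\Q_pY)$, with the standard action of $\SL_2$. For $R=\sum c_jX^jY^{m-j}$ and $t\ge0$, put $|R|_t=\max|c_j|p^{-jt}$ and $|R|=|R|_0$. Let $\gamma_0=1,\gamma_1,\dots,\gamma_p$ represent the left cosets of the upper Iwahori subgroup in $\SL_2(\Z_p)$, and put $|R|_{i,t}=|\gamma_i^{-1}R|_t$.

\begin{lemma}\label{lem:zeros}
For $R\in\cP_m$ and $t\ge0$, we have $\prod_{i=0}^p|R|_{i,t}\ge p^{-mt}|R|^{p+1}$.
\end{lemma}

\begin{proof}
The norms are multiplicative, so it suffices to treat a linear form of norm one over $\overline\Q_p$. Each factor is then at least $p^{-t}$. It equals one unless the reduction of $R$ is proportional to that of $\gamma_iX$, which happens for at most one $i$.
\end{proof}

The Wronskian is an $\SL_2$-equivariant map $\Wr:\bigwedge^r\cP_m\to\cP_{r(m-r+1)}$. After setting $(X,Y)=(z,1)$ it is the usual Wronskian in $z$. Therefore
\begin{equation}\label{eq:wr-upper}
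 |\Wr(R_1,\dots,R_r)|_{i,t}\le p^{r^2t}\prod_j|R_j|_{i,t}.
\end{equation}
The lower bound is due to Dwork and Robba \cite{DR}. We include the short proof.

\begin{lemma}\label{lem:DR}
If $M\ge\max\{m,1\}$, then $|R_1\wedge\dots\wedge R_r|\le M^{r(r-1)/2}\,|\Wr(R_1,\dots,R_r)|$.
\end{lemma}

\begin{proof}
Give $\Q_p(z)$ the Gauss norm, and put $\partial^{[j]}=(d/dz)^j/j!$, so that $|\partial^{[j]}u|\le|u|$. For $u_1,\dots,u_r\in\Q_p(z)$, let $\mathcal D(u_1,\dots,u_r)$ be the largest norm of an $r\times r$ minor of $(\partial^{[j]}u_a)_{0\le j\le M,\,1\le a\le r}$. We show by induction on $r$ that $\mathcal D\le M^{r(r-1)/2}|\Wr|$. The case $r=1$ is clear.

By the Leibniz rule for $u$ and for $u^{-1}$, multiplying all $u_a$ by $u\ne0$ multiplies both sides by $|u|^r$. We may therefore assume $u_1=1$. Then $\Wr(u_1,\dots,u_r)=\Wr(u_2',\dots,u_r')$. The identity $\partial^{[j]}u=j^{-1}\partial^{[j-1]}u'$ gives $\mathcal D(u_1,\dots,u_r)\le M^{r-1}\mathcal D(u_2',\dots,u_r')$, which completes the induction. Finally, the coordinates of $R_1\wedge\dots\wedge R_r$ are values of these minors at $z=0$.
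\end{proof}

\begin{proposition}\label{prop:rankone}
Put $\delta=1/(2p+5)$, and let $M\ge m$ be sufficiently large in terms of $p$. Let $R_0,\dots,R_p\in\cP_m$ satisfy $\max|R_i|=1$. Put $R_i^*=\sum_{j\ne i}R_j$ and
\[
 g(t)=-\log\max_i|R_i|_{i,t},\qquad g^*(t)=-\log\max_i|R^*_i|_{i,t}.
\]
Suppose that $g(t_0)\ge\frac p{p+1}mt_0+M^{1-\delta}$ for some $t_0\in(0,1]$. Then
\[
 g(t)+g^*(t)\le mt+M^{1-\delta}\qquad\text{for all }t\in(0,1].
\]
\end{proposition}

\begin{proof}
Both functions are concave and nonnegative. We have $g(t)\le mt$. Since $pR_i=\sum_jR_j^*-pR_i^*$, we also have $g^*(t)\le mt+1$. Suppose that the conclusion fails at $t_1$. These bounds force $t_0,t_1\ge M^{-\delta}/2$. By concavity, for $0<\tau\le M^{-\delta}/2$,
\begin{equation}\label{eq:tau}
 g(\tau)\ge\tau\Bigl(\frac{pm}{p+1}+M^{1-\delta}\Bigr),\qquad g(\tau)+g^*(\tau)\ge\tau(m+M^{1-\delta}).
\end{equation}

\emph{Choice of a scale.} Let $y_0,\dots,y_p$ be the standard basis of $\Q_p^{p+1}$. Put $y_i^*=\sum_{j\ne i}y_j$, and define $\Phi:\Q_p^{p+1}\to\cP_m$ by $\Phi(y_i)=R_i$. Choose a basis $u_1,\dots,u_{p+1}$ of $\Z_p^{p+1}$ whose images are orthogonal, of norms $p^{-l_j}$ with $0=l_1\le\dots\le l_{p+1}\le\infty$. One of the $p+1$ intervals $(M^{2j\delta},M^{(2j+2)\delta}]$, $1\le j\le p+1$, contains none of these numbers. Write it as $(Q,QM^{2\delta}]$, and put
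\[
 r=\#\{j:l_j\le Q\}\ge1,\qquad \tau=\tfrac12QM^{2\delta-1}\le\tfrac12M^{-\delta}.
\]
Let $Z$ be the span of the $u_j$ with $j>r$. Let $\Phi'$ vanish on $Z$ and agree with $\Phi$ on $u_1,\dots,u_r$. Then $\Phi-\Phi'$ has norm at most $p^{-QM^{2\delta}}\le p^{-m\tau-1}$. Hence
\begin{equation}\label{eq:phiprime}
 |\Phi'(y_i)|_{i,\tau}\le p^{-g(\tau)},\qquad|\Phi'(y_i^*)|_{i,\tau}\le p^{-g^*(\tau)}.
\end{equation}

\emph{Choice of vectors.} Give each $y_i$ the value $g(\tau)$ and each $y_i^*$ the value $g^*(\tau)$. Call the family with the larger value \emph{preferred}, choosing either in case of equality. We claim that there are subsets $Y_i\subset\{y_i,y_i^*\}$, each linearly independent modulo $Z$, that satisfy one of the following conditions:
\begin{enumerate}[label=(\alph*)]
\item $y_i\in Y_i$ for at least $r+1$ indices $i$;
\item $\sum\#Y_i\ge2r$, and at least $r$ of the chosen vectors are preferred.
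\end{enumerate}
Work in the $r$-dimensional space $\Q_p^{p+1}/Z$, which is spanned by each family, and put $y=\sum y_i$. If $y=0$, the nonzero $y_i$ span and are dependent, which gives (a). If $y\ne0$, let $Y_i$ be a basis of the span of $y_i$ and $y_i^*$ that contains the preferred vector whenever this is nonzero. The span contains $y$, so $\#Y_i\ge1$. When $r\ge2$, the images of the $y_i$ modulo $y$ span a space of dimension $r-1$ and sum to zero. At least $r$ of them are then nonzero, and $\sum\#Y_i\ge p+1+r\ge2r$. When $r=1$ we have $\sum\#Y_i\ge p+1\ge2$. This gives (b).

In case (a) we have $r\le p$, so $(r+1)p/(p+1)\ge r$. In both cases, \eqref{eq:tau} shows that the total values $w_i$ of the sets $Y_i$ satisfy
\begin{equation}\label{eq:total}
 \sum_iw_i\ge\tau(rm+M^{1-\delta}).
\end{equation}
There are finitely many possible families $(Y_i)$, and the Grassmannians over $\Q_p$ are compact. We may therefore also require that the exterior product of each $Y_i$ has norm at least $c$ in the exterior algebra of $\Q_p^{p+1}/Z$, where $c>0$ depends only on $p$.

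\emph{The Wronskian.} Put $\Psi=\Wr(\Phi u_1,\dots,\Phi u_r)$. Lemma~\ref{lem:DR} gives $|\Psi|\ge M^{-r^2}p^{-rQ}$. Complete $Y_i$ by some of $u_1,\dots,u_r$ to a basis modulo $Z$ whose determinant has absolute value at least $c$. Computing the Wronskian in this basis, \eqref{eq:wr-upper} and \eqref{eq:phiprime} give $|\Psi|_{i,\tau}\le c^{-1}p^{r^2\tau-w_i}$. Since $\deg\Psi\le rm$, Lemma~\ref{lem:zeros} now yields
\[
 \sum_iw_i\le rm\tau+O(Q+\log M)=rm\tau+O(Q).
\]
As $\tau M^{1-\delta}=QM^\delta/2$, this contradicts \eqref{eq:total} for large $M$.
\end{proof}

\section{Convexity along the apartment}\label{sec:apartment}

We now transfer Proposition~\ref{prop:rankone} to automorphic forms. For a root $\alpha=\be_a-\be_b$, let $H_\alpha\subset K$ be the copy of $\SL_2(\Z_p)$ in the ordered coordinates $(a,b)$. Let $\Xi_\alpha$ be the set of weights of the vectors in $V$ fixed by the root subgroup of $\alpha$. For $\xi\in\Xi_\alpha$ and $d\in\R^n$, put
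\[
 \beta_\xi(d)=\ip\xi d-\frac{\ip\xi\alpha\ip\alpha d}{p+1}.
\]

\begin{lemma}\label{lem:test}
Let $0\ne f\in\cS$ and $\ip\alpha y=0$. There are $\xi\in\Xi_\alpha$ and a $\Q_p$-linear map $\Lambda:\cS\to\cP_m$, where $m=\ip\xi\alpha$, with the following properties. Put $\bar\xi=\xi-\frac m2\alpha$. Then
\begin{align}
 \log|\Lambda f|+\ip{\bar\xi}y&\ge\log\|f\|_y-O(\ell),\label{eq:test1}\\
 \log|\gamma^{-1}\Lambda(\gamma f_1)|_t+\tfrac12mt+\ip{\bar\xi}x&\le\log\|f_1\|_x\label{eq:test2}
\end{align}
for all $f_1\in\cS$, all $\gamma\in H_\alpha$ and all $x$ with $\ip\alpha x=-t\le0$.
\end{lemma}

\begin{proof}
Choose a weight $\mu$ attaining $\|f\|_y$. By the Hahn--Banach theorem over $\Q_p$, there are $\Q_p$-linear forms $\chi$ on $\cB$ and $\zeta$ on $V_\mu$, of norm at most one, such that $|(\chi\otimes\zeta)f_\mu|\ge\|f_\mu\|/p$. Extend $\zeta$ by zero on the other weight spaces.

Let $\int$ be the invariant functional on $\Q[\SL_2]$ given by Haar measure on $\mathrm{SU}(2)$, extended $\Q_p$-linearly. On a monomial of degree at most $2N$ in the matrix entries, its value is zero or $\pm\int_0^1z^i(1-z)^j\,dz$ with $i+j\le N$. This rational number has $p$-adic absolute value at most $N+1$. Let $\epsilon_{m,j}$ be the monomial basis of $\cP_m$. For $m\le N$, the $\SL_2$-equivariant maps
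\[
 \rho_{m,j}:V\to\cP_m,\qquad\rho_{m,j}(u)=\int\zeta(gu)\,g^{-1}\epsilon_{m,j}\,dg
\]
therefore have norm at most $N+1$. They vanish on the weight spaces outside $\mu+\Z\alpha$. Schur orthogonality gives $\zeta=\sum_{m,j}(m+1)\,\epsilon_{m,j}^*\circ\rho_{m,j}$, so $|(\chi\otimes\rho_{m,j})f|\ge\|f_\mu\|/p$ for some $m,j$.

Scale this map to a map $\rho$ of norm one, and put $\Lambda=\chi\otimes\rho$. Let $\xi$ be the weight in $\mu+\Z\alpha$ with $\ip\xi\alpha=m$. It lies in $\Xi_\alpha$ by complete reducibility. Since $N=O(k)$, we obtain \eqref{eq:test1}. Moreover $\gamma^{-1}\Lambda\gamma=(\chi\circ\gamma)\otimes\rho$ has norm at most one, and it maps the weight $\bar\xi+(j-\frac m2)\alpha$ to the line spanned by $X^jY^{m-j}$. This gives \eqref{eq:test2}.
\end{proof}

\begin{proposition}\label{prop:wall}
Let $y$ lie on the wall $\ip\alpha x=r$ and on no other wall. Let $C$ and $C'$ be the adjacent alcoves, with $\ip\alpha x<r$ on $C$. Let $0\ne f\in\cS^{I_C}$ and $f'=e_{C'}f$.
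\begin{enumerate}[label=(\arabic*)]
\item We have $\|f\|_y\le\|f'\|_y\le p\|f\|_y$.
\item Suppose that some $d_0$ with $0<\ip\alpha{d_0}\le1$ satisfies
\begin{equation}\label{eq:hyp}
 \log\|f\|_y-\log\|f\|_{y-d_0}\ge\max_{\xi\in\Xi_\alpha}\beta_\xi(d_0)+E .
\end{equation}
Then every $d$ with $0<\ip\alpha d\le1$ satisfies
\[
 \log\|f\|_{y-d}+\log\|f'\|_{y+d}\ge2\log\|f\|_y-E .
\]
\end{enumerate}
\end{proposition}

\begin{proof}
After applying some $\theta_\nu$ we may assume $r=0$. Then $I_C\cap H_\alpha$ is the upper Iwahori subgroup, and $pf'=\sum_{z=0}^{p-1}\left(\begin{smallmatrix}1&0\\z&1\end{smallmatrix}\right)f$. Let $w\in H_\alpha$ be the Weyl element. We obtain
\[
 \gamma_i(pwf')=\sum_{j\ne i}\gamma_jf,\qquad f=\sum_i\gamma_iwf'-pwf'.
\]
As $H_\alpha$ preserves $\|\cdot\|_y$, this proves (1).

Take $\Lambda$ and $\xi$ from Lemma~\ref{lem:test}. Let $R_i$ be the forms $\Lambda(\gamma_if)$, multiplied by a common scalar so that $\max|R_i|=1$. Put $t=\ip\alpha d$. Apply \eqref{eq:test2} to $f$ at $y-d$, and to $pwf'$ at $y+wd$. Together with \eqref{eq:test1}, this gives
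\begin{align*}
 g(t)&\ge\log\|f\|_y-\log\|f\|_{y-d}+\tfrac12mt-\ip{\bar\xi}d-O(\ell),\\
 g^*(t)&\ge\log\|f\|_y-\log\|f'\|_{y+d}+\tfrac12mt+\ip{\bar\xi}d-O(\ell).
\end{align*}
We have $\beta_\xi(d)+\frac12mt-\ip{\bar\xi}d=\frac p{p+1}mt$. So \eqref{eq:hyp} and the first line give $g(t_0)\ge\frac p{p+1}mt_0+E/2$ for $t_0=\ip\alpha{d_0}$. Thus Proposition~\ref{prop:rankone} applies, with $M$ a fixed multiple of $k$. Adding the two lines proves (2), because $M^{1-\delta}+\ell=o(E)$.
\end{proof}

Under \eqref{eq:sym}, the relevant directions are
\[
 d_{ab}=\be_a-p\,\be_b\qquad(a\ne b).
\]
For $\alpha=\be_a-\be_b$ and $\xi\in\Xi_\alpha$, the branching rule from $\GL_n$ to $\GL_2$ gives $\lambda_n\le\xi_b\le\lambda_2$. Hence \eqref{eq:sym} implies
\begin{equation}\label{eq:beta}
 \beta_\xi(d_{ab})=-(p-1)\xi_b=O(E).
\end{equation}

\begin{lemma}\label{lem:initial}
Assume \eqref{eq:sym}. If $0\ne f\in\cS$ is fixed by $H_\alpha$, where $\alpha=\be_a-\be_b$, and if $y_a=y_b$, then
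\[
 \log\|f\|_{y+td_{ab}}\ge\log\|f\|_y-O(E)\qquad(0\le t\le1).
\]
In particular, for $0\ne f\in\cS^K$ the point $\mu(f)/k$ lies within $o(1)$ of $\cR$.
\end{lemma}

\begin{proof}
Take $\Lambda$ and $\xi$ from Lemma~\ref{lem:test}, and put $d=td_{ab}$ and $t'=\ip\alpha d$. By Lemma~\ref{lem:zeros}, $|\Lambda f|_{i,t'}\ge p^{-mt'/(p+1)}|\Lambda f|$ for some $i$. We have $\gamma_if=f$, and $\|f\|_{y+d}=\|f\|_{y+wd}$ for the Weyl element $w\in H_\alpha$. So \eqref{eq:test1} and \eqref{eq:test2} give
\[
 \log\|f\|_{y+d}\ge\log\|f\|_y+\beta_\xi(d)-O(\ell).
\]
The first assertion follows from \eqref{eq:beta}.

For $a<b$, write $x_0=y+td_{ab}$ with $y_a=y_b$ and $t>0$. For $f\in\cS^K$, convexity then gives $\ip{\mu(f)}{d_{ab}}\ge-O(E)$. The coordinates of $\mu(f)$ are at least $\lambda_n=O(E)$ and have sum $k+O(E)$. This proves the second assertion.
\end{proof}

\begin{notation}\label{not:phi}
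For $0\ne f\in\cS^I$ and $x$ in an alcove $C$, put
\[
 \phi_f(x)=\log\|e_Cf\|_x .
\]
We use this function on the dominant chamber $x_1>\dots>x_n$, and on all of $\R^n$ when $f\in\cS^K$. In the latter case it is $S_n$-invariant.

For $C$ in the dominant chamber, the Iwahori factorization shows that $e_Cf$ is the average of $f$ over the lower unipotent part of $I_C$. This group grows when we cross a wall $\ip\alpha x=r\ge1$ from $C$ to $C'$ in the direction of the positive root $\alpha$. Hence $e_{C'}f=e_{C'}e_Cf$, and Proposition~\ref{prop:wall} applies to $e_Cf$. If $f\in\cS^K$, the same holds by symmetry at every wall $\ip\alpha x=r\ge1$. If $f\in\cS^K$ and $y$ lies only on the wall $\ip\alpha x=0$, then $P_y=I_CH_\alpha=I_{C'}H_\alpha$. In that case $e_Cf=e_{C'}f$, and this form is fixed by $H_\alpha$.

Thus $\phi_f$ is finite, is convex on each alcove, and jumps by at most $1$ across a wall. A point $y$ on exactly one wall is \emph{good} for $f$ if, for one of the two limiting values $\phi_f(y)$,
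\[
 \phi_f(y-d)+\phi_f(y+d)\ge2\phi_f(y)-E
\]
whenever $y\pm d$ lie in the two adjacent alcoves. Condition \eqref{eq:hyp} for $e_Cf$ makes $y$ good. For $f\in\cS^K$, such points on the walls through the origin are always good.

Consider a fixed segment of direction $d$ that crosses walls transversally and one at a time. Subdivide it at the crossings, and at the points that differ by $\pm\eta d$ from a crossing or an endpoint, where $\eta>0$ is fixed and small. Further division points off the walls may be prescribed in advance. On each piece, $\phi_f$ extends to a convex function. Let $\sigma_1,\sigma_2,\dots$ be the successive \emph{chord slopes}, measured per unit of $d$. Then
\begin{equation}\label{eq:chords}
 \sigma_{j+1}\ge\sigma_j-O(E)
\end{equation}
whenever the division point between them is off the walls or is good. The increment of $\phi_f$ along the segment is the sum of the increments on the pieces, up to $O(1)$.
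\end{notation}

\section{The Hecke operators at \texorpdfstring{$p$}{p} and the distribution of slopes}\label{sec:hecke}

The proof now has three steps. We first show that one application of a Hecke operator cannot appreciably decrease the leading weight in the corresponding direction. We then iterate, and use Proposition~\ref{prop:projectors} to compare leading weights with slopes. Finally we count leading weights. As before, $S$ denotes $\cS^K$ or $\cS^I$.

\begin{definition}\label{def:monotone}
Let $U$ be a Hecke operator at $v$ on $S$, independent of $k$. Let $\nu\in\Z^n$ and $c_0\in[-\infty,\infty)$, and write $z^+=\max\{z,c_0k\}$. We call $U$ \emph{monotone for $\nu$ above $c_0$} if there is a subspace $S^\circ\subset S$ of codimension $O(\ell^{-4}\dim S)$ such that every nonzero $f\in S^\circ$ satisfies $Uf\ne0$ and
\begin{equation}\label{eq:step}
 \ip{\mu(f)}\nu^+-O(E)\le\bigl(\log\|Uf\|-\log\|f\|\bigr)^+\le\ip{\mu(Uf)}\nu^++O(E).
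\end{equation}
\end{definition}

\subsection{The Iwahori operators}

For dominant $\nu\in\Z^n$, let $U_\nu=e_{C_0}\theta_\nu$, acting on $\cS^I$. For any $\nu\in\Z^n$ we have $e_{C_0}\theta_\nu=\theta_\nu e_{C_0+\nu}$, and therefore
\begin{equation}\label{eq:U}
 \log\|e_{C_0}\theta_\nu f\|_x=\phi_f(x+\nu)\qquad(x\in C_0).
\end{equation}
In particular, $\mu(f)$ and $\mu(U_\nu f)$ are the gradients of $\phi_f$ at $x_0$ and at $x_0+\nu$.

\begin{proposition}\label{prop:U}
Under the hypothesis of Theorem~\ref{thm:regular}, let $\nu$ be strictly dominant. Then $U_\nu$ is monotone for $\nu$ above some $c_0<\ip{\lambda_\infty}\nu$ that depends only on $p$, $\lambda_\infty$ and $\nu$.
\end{proposition}

\begin{proof}
Let $\alpha$ be a positive root. On the convex hull of $S_n\lambda_\infty$, the function $\ip\xi\nu$ is maximal only at $\xi=\lambda_\infty$, where $\ip\xi\alpha>0$. So $\beta_\xi(\nu)<\ip{\lambda_\infty}\nu$ on the part of this polytope where $\ip\xi\alpha\ge0$. By compactness, there are $c_0<\ip{\lambda_\infty}\nu$ and $\epsilon>0$ such that $\beta_\xi(\nu)\le(c_0-\epsilon)k$ for all positive $\alpha$ and all $\xi\in\Xi_\alpha$.

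Let $0\ne f\in\cS^I$, and consider the segment from $x_0$ to $x_0+\nu$. If the chord slope just before a crossing is at least $c_0k$, then \eqref{eq:hyp} holds with $d_0=\eta\nu$, and the crossing is good. Hence $\sigma_{j+1}^+\ge\sigma_j^+-O(E)$ for all $j$. The first chord slope is at least $\ip{\mu(f)}\nu$, and the last is at most $\ip{\mu(U_\nu f)}\nu$. By \eqref{eq:U}, $\log\|U_\nu f\|-\log\|f\|$ is a weighted mean of the chord slopes, up to $O(1)$. This gives the right inequality in \eqref{eq:step}. The left one is trivial unless $\ip{\mu(f)}\nu$ exceeds $c_0k$ by a large multiple of $E$, and then all chord slopes are at least $\ip{\mu(f)}\nu-O(E)$.
\end{proof}

\subsection{The spherical operators}

In this subsection we assume \eqref{eq:sym}. Let $V''$ be the representation of $\GL_{n-1}$ of highest weight $(\lambda_2,\dots,\lambda_n)$. The space $V$ is generated from $V''$ by the commuting root vectors of the linearly independent roots $\be_b-\be_1$. Together with Weyl's dimension formula, this gives
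\begin{equation}\label{eq:mult}
 \dim V_\mu\le\dim V'',\qquad\dim V\sim\frac{k^{n-1}}{(n-1)!}\dim V'' .
\end{equation}

Define $S^\circ\subset\cS^K$ by the following linear conditions on $f$. For each alcove $C$ meeting $[-1,2]^n$, the values of $e_Cf$ at the representatives of Section~\ref{sec:setup}(9) have no component of any weight $\mu$ such that $|\ip\mu{d_{ab}}|<\Delta$ for some $a\ne b$. There are $O(\Delta k^{n-2})$ such weights. By \eqref{eq:mult}, $S^\circ$ has codimension $O(\ell^{-4}\dim\cS^K)$. For $0\ne f\in S^\circ$, every one-sided derivative of $\phi_f$ in a direction $d_{ab}$ on these alcoves has absolute value at least $\Delta$.

Fix $1\le i<n$, and call $(a,b)$ \emph{mixed} if $a\le i<b$. The \emph{depth} of a point $x$ is
\[
 2\,\#\{(a,b)\text{ mixed}:x_a-x_b>1\}+\#\{(a,b)\text{ mixed}:x_a-x_b=1\}.
\]
It is at most $n^2$. Put $\varrho_j=(2p+1)^{-j-2}$. The next lemma verifies \eqref{eq:hyp} at the walls through $\omega_i$ by following auxiliary segments back to the walls through the origin.

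\begin{lemma}\label{lem:star}
Let $(a,b)$ be mixed. Let $x$ be a generic point of $\R^n$ or of the wall $x_a-x_b=1$. Suppose that $x$ has depth $j$ and that $|x-\omega_i|_\infty\le\varrho_j$. Let $0\ne f\in S^\circ$. On the segment of direction $d_{ab}$ from the wall $x_a=x_b$ to $x$, every chord slope of $\phi_f$ after the first is at least $\Delta-O(E)$. If $x_a-x_b=1$, then $x$ is good for $f$.
\end{lemma}

\begin{proof}
We use induction on $j$, and write $\varrho=\varrho_j$. The segment consists of the points $x-td_{ab}$. As $t$ increases from $0$, the $a$-th coordinate decreases and the $b$-th increases, until they meet within $\varrho$ of $p/(p+1)$. All coordinates stay in $[-\varrho,1+\varrho]$.

Let $y$ be an interior crossing with a wall that does not pass through the origin. Then $y_{a'}-y_{b'}=1$ for some $a',b'$, so $y_{a'}\ge1-\varrho$ and $y_{b'}\le\varrho$. It follows that $(a',b')$ is mixed, that $a'=a$ or $b'=b$, and that $t\le2\varrho$. Hence $|y-\omega_i|_\infty\le(2p+1)\varrho=\varrho_{j-1}$. All mixed differences are nonincreasing in $t$, so $y$ has depth less than $j$. (In particular, there is no such $y$ when $j=0$.) Since $y$ is a generic point of its wall, it is good by induction. The crossings with walls through the origin are also good. So \eqref{eq:chords} holds along the whole segment.

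Let $C$ be the first alcove on the segment. By Notation~\ref{not:phi}, $e_Cf$ is fixed by $H_\alpha$, where $\alpha=\be_a-\be_b$. Lemma~\ref{lem:initial} gives $\sigma_1\ge-O(E)$. By convexity, the derivative at the end of the first piece is at least $-O(E)$. Since $f\in S^\circ$ and $E=o(\Delta)$, this derivative is at least $\Delta$. Thus $\sigma_2\ge\Delta$, and the first assertion follows.

If $x$ is on the wall, the bound for the last chord slope and \eqref{eq:beta} give \eqref{eq:hyp} with $d_0=\eta d_{ab}$. So $x$ is good. For a given $x$, the induction uses finitely many segments, all independent of $k$ and $f$, so the implied constants are uniform.
\end{proof}

\begin{proposition}\label{prop:T}
The operator $T_i=e_K\theta_{\omega_i}$ on $\cS^K$ is monotone for $\omega_i$ above $-\infty$.
\end{proposition}

\begin{proof}
Write $\omega=\omega_i$, and let $0\ne f\in S^\circ$. The segment from $x_0$ to $x_0+\omega$ crosses only the mixed walls $x_a-x_b=1$. It crosses them at generic points within $3|x_0|_\infty$ of $\omega$, which are good by Lemma~\ref{lem:star}. By \eqref{eq:chords} and \eqref{eq:U}, inequality \eqref{eq:step} holds with $c_0=-\infty$ and with $U_\omega f$ in place of $Uf$.

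It remains to compare $T_if$ with $U_\omega f$. The form $\theta_\omega f$ is fixed by the parahoric subgroup $K\cap P_{-\omega}$. The Bruhat decomposition of $K$ therefore gives
\[
 T_if=\sum_{\omega'\in S_n\omega}c_{\omega'}\,e_{C_0}\theta_{\omega'}f,
\]
with positive rational numbers $c_{\omega'}$ independent of $k$. Each $\omega'\ne\omega$ equals $w\omega$, where $w\ne1$ is a product of disjoint transpositions of mixed pairs. By \eqref{eq:U} and symmetry, $\log\|e_{C_0}\theta_{\omega'}f\|=\phi_f(\omega+wx_0)$.

Let $x'$ be a permutation of $x_0$, and let $(a,b)$ be mixed with $x'_a>x'_b$. Put $t=(x_a'-x_b')/p$. Exchanging the two coordinates sends $x'$ to $x'-td_{ab}-(p-1)t\be_a$, and the intermediate point $x'-td_{ab}$ is generic. Lemma~\ref{lem:star} gives
\[
 \phi_f(\omega+x'-td_{ab})\le\phi_f(\omega+x')-t\Delta+O(E).
\]
Subtracting $(p-1)t\be_a$ increases $\phi_f$ by at most $O(E)$, because all weights have $\mu_a\ge\lambda_n$. Applying this to the transpositions in $w$ one at a time, we find a constant $c>0$ such that
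\[
 \phi_f(\omega+wx_0)\le\phi_f(\omega+x_0)-c\Delta .
\]
Hence $\|T_if-c_\omega U_\omega f\|<\|c_\omega U_\omega f\|$. So $T_if$ and $U_\omega f$ have the same leading weight, and the logarithms of their norms differ by $O(1)$.
\end{proof}

\subsection{Leading weights and eigenvalues}

Define the \emph{size} of an eigenvalue $z\in\overline\Q_p$ to be $k^{-1}\log|z|\in[-\infty,\infty)$. An interval $(a,b]$ with $a=-\infty$ is understood to contain $-\infty$, and we allow $b=\infty$.

\begin{proposition}\label{prop:localize}
Let $U$ be monotone for $\nu$ above $c_0$. Fix $a<b$ with $b>c_0$, and with $a>c_0$ or $a=-\infty$. Let $Z\subset S$ be the sum of the generalized eigenspaces of $U$ of size in $(a,b]$. Then $Z$ has a subspace of codimension $o(\dim S)$ whose nonzero elements satisfy
\[
 ak-O(k/\ell)\le\ip{\mu(f)}\nu\le bk+O(k/\ell).
\]
\end{proposition}

\begin{proof}
Let $S'$ be as in Proposition~\ref{prop:projectors}, and put $J=\lceil\ell^3\rceil$. The operator $U$ preserves each $S[\pi]$ and has norm at most $p^{O(k)}$. For $f\in Z\cap S'$, each component $f_\pi$ lies in $Z\cap S[\pi]$. It is therefore killed by a monic polynomial in $U$ of degree $d=O(1)$ whose roots have size in $(a,b]$.

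Suppose $b<\infty$. Modulo this polynomial, $X^J\equiv\sum_{j<d}z_jX^j$ with $|z_j|\le p^{(J-j)bk}$. Hence $\|U^Jf_\pi\|\le p^{Jbk+O(k)}\|f_\pi\|$, and Proposition~\ref{prop:projectors} gives
\begin{equation}\label{eq:forward}
 \|U^Jf\|\le p^{Jbk+O(k\ell^2)}\|f\| .
\end{equation}
If $a>-\infty$, then $U$ is invertible on $Z$, and $X^{-J}\equiv\sum_{j<d}z'_jX^j$ with $|z'_j|\le p^{-(J+j)ak}$. In the same way,
\begin{equation}\label{eq:backward}
 \|U^{-J}f\|\le p^{-Jak+O(k\ell^2)}\|f\| .
\end{equation}

Now impose on $f\in Z\cap S'$ the conditions $U^jf\in S^\circ$ for $0\le j<J$, and also for $-J\le j<0$ if $a>-\infty$. They have codimension $O(J\ell^{-4}\dim S)=o(\dim S)$. For such an $f\ne0$, put $g_j=\log\|U^{j+1}f\|-\log\|U^jf\|$. Iterating \eqref{eq:step} gives
\[
 \ip{\mu(f)}\nu^+\le g_j^++O(JE)\quad(0\le j<J),\qquad
 \ip{\mu(f)}\nu^+\ge g_j^+-O(JE)\quad(-J\le j<0).
\]
By \eqref{eq:forward}, some $g_j$ with $j\ge0$ is at most $bk+O(k/\ell)$. By \eqref{eq:backward}, some $g_j$ with $j<0$ is at least $ak-O(k/\ell)$. Since $JE=O(k/\ell^2)$ and the finite endpoints exceed $c_0$, both bounds follow.
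\end{proof}

\subsection{Proof of the main theorems}

We combine Proposition~\ref{prop:localize} with \eqref{eq:count}. This gives upper bounds for the number of eigenforms in a box, and comparison of total masses turns them into equalities.

\begin{proof}[Proof of Theorem~\ref{thm:main}]
The vertices of $\cR$ are the points $(p^{j-1},\dots,p,1,0,\dots,0)/[j]$ for $1\le j\le n$. They form a triangular matrix of determinant $1/[n]!$. So $\cR$ occupies the fraction $1/[n]!$ of the standard simplex. Let $\mathfrak m$ be the uniform probability measure on $\cR$.

Let $\Omega=\prod_{i=1}^{n-1}(a_i,b_i]$ be a box, and let $\Omega^\flat$ be the set of $x$ with $(\ip x{\omega_i})_i\in\Omega$. Let $S_\Omega\subset\cS^K$ be spanned by the eigenforms whose $T_i$-eigenvalue has size in $(a_i,b_i]$ for each $i$. Apply Propositions~\ref{prop:T} and~\ref{prop:localize} to each $T_i$, and use Lemma~\ref{lem:initial}. We obtain a subspace of $S_\Omega$, of codimension $o(\dim\cS^K)$, on which $\mu(f)/k$ satisfies the inequalities defining $\Omega^\flat\cap\cR$ up to $o(1)$. By \eqref{eq:count}, \eqref{eq:mult} and a count of lattice points,
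\[
 \limsup_{k\to\infty}\frac{\dim S_\Omega}{\dim\cS^I}\le\frac{\mathfrak m(\Omega^\flat)}{[n]!},
 \qquad\text{that is,}\qquad
 \limsup_{k\to\infty}\frac{\dim S_\Omega}{\dim\cS^K}\le\mathfrak m(\Omega^\flat).
\]
Every box belongs to a finite partition of $[-\infty,\infty)^{n-1}$ into boxes. Over such a partition, the proportions $\dim S_\Omega/\dim\cS^K$ sum to one, and so do the masses $\mathfrak m(\Omega^\flat)$. Hence each proportion tends to $\mathfrak m(\Omega^\flat)$. In other words, the vector $(t_1,\dots,t_{n-1})$ of sizes converges in law to the vector of partial sums of a uniform point of $\cR$.

Put $t_0=0$ and $t_n=\sum\lambda_i/k=1+o(1)$. Up to a fixed nonzero factor, the eigenvalue of $T_i$ is the $i$-th elementary symmetric function of the $\psi_j(p)^{-1}$. By the theory of Newton polygons, $i\mapsto(s_1+\dots+s_i)/k$ is the least concave majorant of $i\mapsto t_i$, up to $O(1/k)$. The majorant depends continuously on the $t_i$, and the partial sums of a point of $\cR$ are already concave. Therefore $\mathfrak m_k\to\mathfrak m$.
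\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:regular}]
The space $\pi_v^I$ maps isomorphically onto the unramified part of the Jacquet module of $\pi_v$ for the lower Borel subgroup, and $U_\nu$ corresponds to $\theta_\nu$ \cite[Section~2]{Cas}. So the joint generalized eigenspaces of the $U_\nu$ on $\cS^I$ are indexed by the unramified characters $\psi$ in the normalized Jacquet modules. Put $x(\psi)=(v_p(\psi_j(p))/k)_j$. The corresponding eigenvalue of $U_\nu$ has size $\ip{x(\psi)}\nu+O(1/k)$. For the $K$-invariant norm $\|\cdot\|_0$, the operator $U_{\omega_i}$ has norm at most $p^{\ip\lambda{\omega_i}+O(1)}$. Hence all the points $x(\psi)$ lie within $o(1)$ of the cone
\[
 \mathcal C=\lambda_\infty-\sum_{a<b}\R_{\ge0}(\be_a-\be_b).
\]

Choose strictly dominant $\nu_1,\dots,\nu_{n-1}\in\Z^n$ which, with $\omega_n$, form a basis of $\R^n$. Let $c_{0,i}$ be the thresholds of Proposition~\ref{prop:U}, and choose $a_i$ with $c_{0,i}<a_i<\ip{\lambda_\infty}{\nu_i}$. Take $a_1$ so close to $\ip{\lambda_\infty}{\nu_1}$ that $\ip x{\nu_i}>a_i$ for all $i\ge2$ on the compact set $\mathcal C\cap\{\ip x{\nu_1}\ge a_1\}$.

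In the coordinates $\ip x{\nu_i}$, consider a finite partition of $\prod(a_i,\infty)$ into boxes, together with the half-space $\ip x{\nu_1}\le a_1$. For large $k$, these sets contain the sizes of all joint eigenvalues on $\cS^I$. The weights of $V$, divided by $k$ and counted with multiplicity, become equidistributed for $\DHm$ \cite{Hec}. This measure is supported in $\mathcal C$ and is absolutely continuous there. By Proposition~\ref{prop:localize} and \eqref{eq:count}, the upper limit of the proportion of $\cS^I$ belonging to each of our sets is at most its $\DHm$-measure. As in the preceding proof, equality follows by summation. Thus the $x(\psi)$ become equidistributed for $\DHm$ on the open set where $\ip x{\nu_i}>a_i$ for all $i$.

Let $\mathcal U$ be a small ball about $\lambda_\infty$ whose closure lies in this open set and in the dominant chamber. If $x(\psi)\in\mathcal U$, then no ratio $\psi_a(p)/\psi_b(p)$ equals $p^{\pm1}$, so the principal series induced from $\psi$ is irreducible \cite{BZ}. It has a line of $K$-fixed vectors. Its Jacquet module consists of the $n!$ permutations of $\psi$, exactly one of which gives a point of $\mathcal U$. So the points $x(\psi)\in\mathcal U$ arising from $\cS^I$ coincide, with multiplicities, with the points $s(\pi)/k\in\mathcal U$ arising from $\cS^K$. Since $\dim\cS^I=[n]!\dim\cS^K$, the theorem follows.
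\end{proof}

\begin{remark}\label{rem:LR}
The two theorems suggest a formula in every direction. Suppose that $p-1$ divides $\sum\lambda_i$, and let $c_{\lambda,\nu}^{p\nu}$ be the multiplicity of the representation of highest weight $p\nu$ in the tensor product of those of highest weights $\lambda$ and $\nu$. We expect $\mathfrak m_k$ to be asymptotic to the normalization of
\[
 \sum_{\nu\text{ dominant}}c_{\lambda,\nu}^{p\nu}\,\delta_{(p-1)\nu/k}.
\]
For $\lambda=(k,0,\dots,0)$, Pieri's rule turns this into Theorem~\ref{thm:main}. Near a regular $\lambda$, the coefficient is the multiplicity of the weight $(p-1)\nu$ in $V$, in agreement with the shape of the density in Theorem~\ref{thm:regular}. We do not prove the general formula. Elsewhere in the weight polytope, a weight space can meet $\SL_2$-constituents on both sides of the threshold in \eqref{eq:hyp}, and the norms $\|\cdot\|_x$ do not separate them.
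\end{remark}

\end{document}
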